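\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}^{2}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title[Divisor complements and Kodaira dimension]{Divisor complements and the Kodaira dimension of symplectic $4$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if the complement of a symplectic divisor in a closed symplectic $4$--manifold $Y$ embeds in a closed symplectic $4$--manifold $X$, then the Kodaira dimension of $X$ is at least that of $Y$. Outside the rational and ruled case, the numbers $K^2$ and $K\cdot[\omega]$ of the minimal model are monotone too, and they are superadditive for disjoint embeddings. Thus no rational blowdown, star surgery, or other replacement of a negative definite configuration by a symplectic filling can lower the Kodaira dimension; the unchaining conjecture of Baykur, Hayano and Monden is a special case. We also show that the minimal resolution of a normal surface singularity minimizes $2e+3\sigma$ among all minimal symplectic fillings of its link, and that the Kodaira dimension and canonical volume of a compactification are symplectic invariants of an affine surface. The main ingredient is that curves with arbitrary singularities can be realized in minimal symplectic $4$--manifolds with $K^2=0$.
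\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Many constructions of symplectic $4$--manifolds keep the complement of a configuration of symplectic surfaces and put something new in place of its neighborhood. Symplectic sums \cite{Gompf}, rational blowdowns \cite{FS, Symington} and star surgeries \cite{KS} are of this kind. So is the inverse of the \emph{unchaining} surgery of Baykur, Hayano and Monden \cite{BHM}. Those authors used unchaining to pass from surfaces of general type to symplectic Calabi--Yau surfaces, and from there to rational surfaces. They conjectured that it never raises the symplectic Kodaira dimension $\kappa$ \cite[Conjecture 3.5]{BHM}.

Behind this conjecture is a general question: in which direction can cut-and-paste move a manifold through the Kodaira classification? Algebraic geometry has a uniform answer. In a degeneration, the plurigenera of the components of the special fiber add up to at most those of the general fiber; see \cite{Takayama}. In this article we prove a symplectic counterpart in dimension four, with no degeneration assumed.

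For a closed symplectic $4$--manifold $X$ that is not rational or ruled, we write
\[
v(X)=K_{\min}^2,\qquad d(X)=K_{\min}\cdot[\omega_{\min}]
\]
for the \emph{canonical volume} and the \emph{canonical degree} of its minimal model. For rational and ruled surfaces we put $v=d=0$. A \emph{symplectic divisor} is a finite union of closed embedded symplectic surfaces that meet $\omega$--orthogonally, without triple points. The genera, the self-intersections and the intersection graph are arbitrary.

\begin{theorem}\label{main}
Let $X,Y_1,\dots,Y_r$ be closed connected symplectic $4$--manifolds, and let $D_a\subset Y_a$ be symplectic divisors. If the disjoint union of the complements $Y_a\setminus D_a$ embeds symplectically in $X$, then
\[
\kappa(X)\ \geq\ \max_a \kappa(Y_a),\qquad v(X)\ \geq\ \sum_a v(Y_a),\qquad d(X)\ \geq\ \sum_a d(Y_a).
\]
\end{theorem}

Nothing is assumed about the rest of $X$, or about minimality. When the divisor is a single smooth surface, one can cut $X$ along a circle bundle and view it as a symplectic sum. In that case the inequality for $\kappa$ is due to Li and Yau \cite{LiYau} in positive genus and to Dorfmeister \cite{Dorf2} in genus zero, following Usher's work on minimality and on sums of Kodaira dimension zero \cite{Usher1, Usher2}. For a general divisor the boundary of a neighborhood is a graph manifold, and there is no circle action to cut along.

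Our first application treats all surgeries along negative definite configurations at once. By Gay and Stipsicz \cite{GaySt}, such a configuration has small neighborhoods with convex boundary.

\begin{theorem}\label{surgery}
Let $N$ be a convex neighborhood of a connected negative definite symplectic divisor in a closed symplectic $4$--manifold $Y$. Let $X$ be obtained from $Y$ by replacing $N$ with any strong symplectic filling $W$ of $\partial N$. Then $\kappa(X)\geq\kappa(Y)$ and $v(X)\geq v(Y)$. If $Y$ is minimal and not rational or ruled, and $W$ is minimal, then $X$ is minimal.
\end{theorem}

In particular, unchaining never raises the Kodaira dimension (Corollary~\ref{unchain}). Since this special case involves a smooth divisor, it can also be deduced from \cite{LiYau}. The minimality statement extends results of Usher \cite{Usher1} and Dorfmeister \cite{Dorf1} for sums.

Our second application concerns the geography of fillings. Stipsicz \cite{Stipsicz} showed that $2e+3\sigma$ is bounded below on the Stein fillings of a fixed contact $3$--manifold, by capping them off and applying Taubes' inequality $K^2\geq0$. For links of singularities we find the sharp bound.

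\begin{theorem}\label{fillings}
Let $\widetilde S$ be a compact neighborhood of the exceptional curve in the minimal resolution of a normal complex surface singularity. Every minimal strong symplectic filling $W$ of the link, with its canonical contact structure, satisfies
\[
2e(W)+3\sigma(W)\ \geq\ 2e(\widetilde S)+3\sigma(\widetilde S).
\]
If the singularity is rational, then $b_2(W)\leq b_2(\widetilde S)$.
\end{theorem}

Even rational singularities have Stein fillings that are not Milnor fibers \cite{PS}, so this does not reduce to deformation theory.

The third application is to affine surfaces. McLean \cite{McLean2} proved that their symplectic structures detect uniruledness. We show that they detect the Kodaira dimension and the canonical volume of a compactification.

\begin{theorem}\label{affine}
Let $A$ be a smooth complex affine surface with its standard symplectic form, and let $Y$ be a smooth projective compactification of $A$. Consider the closed symplectic $4$--manifolds $X$ in which every compact subset of $A$ embeds symplectically after rescaling. The least values of $\kappa(X)$ and $v(X)$ among them are $\kappa(Y)$ and $v(Y)$. In particular, $\kappa(Y)$ and $v(Y)$ depend only on the symplectomorphism type of $A$.
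\end{theorem}

To prove Theorem~\ref{main}, we remove $Y\setminus D$ from $X$ and glue in a substitute of canonical volume zero and very small canonical degree. We show that this exchange neither creates nor destroys exceptional spheres. Taubes' inequalities for the new manifold then become the desired inequalities for $X$. The substitute comes from the following realization theorem, stated precisely in Theorem~\ref{realize}. We have to allow arbitrary singularities, because $D$ acquires them when $Y$ is blown down.

\begin{theorem}\label{realizeintro}
Every configuration of curves $C_i$, with arbitrary genera, arbitrary plane curve singularities and arbitrary canonical degrees $K\cdot C_i\geq 0$, is realized symplectically in a closed minimal symplectic $4$--manifold with $b^+>1$ and $K^2=0$.
\end{theorem}

We do not settle the question that motivates much of \cite{BHM}, namely whether every symplectic Calabi--Yau surface is diffeomorphic to a known one. (Fuller \cite{Fuller} showed that the examples in \cite{BHM} are standard.) What Theorem~\ref{main} says about it is that a manifold of Kodaira dimension zero never contains a divisor complement from a manifold of positive Kodaira dimension.

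\section{Preliminaries}

We collect here the results that we use. Closed manifolds are connected unless stated otherwise. For brevity, \emph{ruled} will mean rational or ruled, with blow-ups allowed.

\subsection{Minimal models and Kodaira dimension}

An \emph{exceptional class} is the class of an embedded symplectic sphere of square $-1$. Let $(X,\omega)$ be closed and not ruled, with canonical class $K$. Almost complex structures below are compatible with $\omega$.

\begin{itemize}
\item[(F1)] There are finitely many exceptional classes $E_1,\dots,E_m$, and they are pairwise orthogonal. Every smoothly embedded sphere of square $-1$ represents some $\pm E_j$. For every $J$, each $E_j$ is represented by a connected union of $J$--holomorphic spheres, and for generic $J$ by one embedded sphere \cite{McDuff, Taubes1, Li1}.
\item[(F2)] The numbers $v(X)=K^2+m$ and $d(X)=(K-\sum E_j)\cdot[\omega]$ are non-negative \cite{Taubes1, Liu}.
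\item[(F3)] For every $J$, the class $2K$ is, in rational homology, a non-negative combination of classes of $J$--holomorphic curves. This is due to Taubes \cite{Taubes1} when $b^+>1$ and to Li and Liu \cite{LiLiu} when $b^+=1$; see also \cite{LiYau}.
\end{itemize}
By (F3) and positivity of intersections, an irreducible $J$--curve $C$ with $K\cdot C<0$ has $C^2<0$. The adjunction formula then gives:
\begin{itemize}
\item[(F4)] An irreducible $J$--curve with $K\cdot C<0$ is an embedded sphere of square $-1$.
\end{itemize}
In the ruled case we need only one fact \cite{McDuff}:
\begin{itemize}
\item[(F5)] If $X$ is ruled, there is $a>0$ such that, for every $J$, every point lies on a non-constant $J$--holomorphic sphere of area at most $a$.
\end{itemize}

The Kodaira dimension is $-\infty$ for ruled manifolds. Otherwise it is $0$, $1$ or $2$ according as $v=d=0$, or $v=0<d$, or $v>0$. Both $\kappa$ and $v$ are invariants of the oriented smooth manifold, and for K\"ahler surfaces $\kappa$ is the usual Kodaira dimension \cite{Li2}.

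\subsection{Symplectic divisors}

Positive transverse double points of symplectic surfaces can be made orthogonal by a small isotopy \cite[Lemma 2.3]{Gompf}. A small neighborhood of a symplectic divisor $D=\bigcup D_i$ is determined up to symplectomorphism by the intersection graph and by the genera, self-intersections and areas of the components \cite{GaySt}. As a model one can take a plumbing of Hermitian holomorphic line bundles that are flat near the double points. So there is a compatible complex structure near $D$ for which $D$ is a complex curve.

For generic $J$ among those making $D$ holomorphic, the simple $J$--spheres not contained in $D$ are regular, so they satisfy $K\cdot C\leq-1$. Those with $K\cdot C=-1$ are transverse to $D$ and miss its double points; see \cite{MO}.

We also use inflation \cite{LM, MO}. Suppose that $\Gamma$ is a component of a symplectic divisor and $\Gamma^2\geq0$. Then for every $t\geq0$ the form can be deformed near $\Gamma$ into the class $[\omega]+t\,\mathrm{PD}[\Gamma]$, keeping the divisor symplectic.

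\subsection{Singular curves}\label{germs}

Two reduced plane curve germs are \emph{equisingular} if their branches can be matched so that multiplicities and proximity relations agree at all infinitely near points on them. If $\{x=0\}$ is not a branch, this type depends only on the orders of contact between the Puiseux series $y=\phi(x)$ of the germ, conjugates included, and on their grouping into branches \cite{Wall}.

We can truncate the series and introduce their terms in order of increasing exponent. It follows that every type is obtained from the germ $y=0$ by finitely many of the following moves; compare \cite{EN}.

\smallskip
\noindent\emph{Cabling move.} Choose a branch with injective parametrization $x=t^n$, $y=\phi(t)$, where $\phi$ is a polynomial. Choose a rational number $\alpha>0$ larger than the $x$--orders of the terms of $\phi$, and larger than the orders of contact of $\phi$ with all other series of the germ. Let $m$ be the denominator of $n\alpha$. Choose $b_1,\dots,b_l\in\C$ with distinct $m$--th powers, one of which may be zero. Replace the branch by the branches
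\begin{equation}\label{cable}
x=t^n,\qquad y=\phi(t)+\epsilon\, b_j\,t^{n\alpha}\qquad (j=1,\dots,l).
\end{equation}
The resulting type does not depend on the values of $\epsilon\neq0$ used in this or in earlier moves.

\begin{definition}
An \emph{abstract curve} consists of a closed oriented surface $\bigsqcup \widetilde C_i$, finitely many reduced plane curve germs, and distinct points of the surface, one for each branch of each germ.

A \emph{realization} in a symplectic $4$--manifold is a map of the surface that is a symplectic embedding away from these points. For each germ, the corresponding points must have a common image, with different images for different germs. Near this \emph{marked point} there must be a complex chart, tamed by $\omega$, in which the image is a holomorphic germ equisingular to the given one, with the given matching of branches. We write $C_i$ for the image of $\widetilde C_i$.
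\end{definition}

\section{Singular curves in manifolds of canonical volume zero}

The goal of this section is the precise form of Theorem~\ref{realizeintro}.

\begin{theorem}\label{realize}
Given an abstract curve and integers $k_i\geq0$, there is a realization in a closed minimal symplectic $4$--manifold $U$ with $b^+(U)>1$, $K_U^2=0$ and $K_U\cdot C_i=k_i$.
\end{theorem}

We first build the curve as a Lagrangian in an elliptic fibration, and then perturb the symplectic form as in \cite[Lemma 1.6]{Gompf}. The smooth parts of the Lagrangian are assembled from pairs of pants, in the spirit of the tropical Lagrangians of Mikhalkin and Matessi \cite{Mikhalkin, Matessi}. The singularities require a separate construction.

\subsection{Lagrangian pieces}

Let $\T=(\C^*)^2$, with coordinates $(z,w)$ and symplectic form $\Rea(d\log z\wedge d\log w)$. This is the product of the plane, with coordinates $(\log|z|,\log|w|)$, and a flat torus $T^2$. Complex curves in $\T$ are Lagrangian. So is the product of any arc in the plane with a linear circle in $T^2$.

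\begin{definition}
A \emph{piece} is a pair $(U,L)$ as follows.
\begin{enumerate}
\item $U$ is a closed, possibly disconnected, symplectic $4$--manifold with a smooth relatively minimal genus one Lefschetz fibration.
\item $L\subset U$ is a compact oriented Lagrangian surface, embedded away from finitely many marked points. Near each of these, $(U,\omega)$ is $(\C^2,\Rea(dx\wedge dy))$ and $L$ is a complex curve with its complex orientation.
\item Each boundary circle of $L$ is an \emph{end}. This means that it has a neighborhood $\Delta\times T^2$, with $\Delta$ a disc and with the form and fibration of $\T$, which meets $L$ in the product of a radius of $\Delta$ with a linear circle. Different ends have disjoint neighborhoods.
\end{enumerate}
\end{definition}

Any two ends, of the same piece or of different pieces, can be \emph{joined}. We take the symplectic sum \cite{Gompf} along the two central fibers. The two sets $(\Delta\setminus0)\times T^2$ are glued by an area preserving inversion of the punctured disc, times an affine area preserving map of $T^2$. We choose these maps to match the two radii and the two circles. Since $-I\in SL_2(\Z)$, we can also match the orientations of the Lagrangians. The result is again a piece.

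We have two sources of pieces.

\smallskip
\noindent\emph{Discs.} A Lefschetz thimble in an elliptic K\"ahler K3 surface is a Lagrangian disc with boundary on a regular fiber. Rescale the form to give the fiber the correct area. Trivialize a neighborhood of this fiber by radial parallel transport, so that the thimble becomes the product of a radius with a circle. In suitable area preserving coordinates on the fiber, the circle is linear. Now compare the form with the product form by Moser's argument. The primitive of their difference given by the radial homotopy vanishes on the thimble, so the Moser isotopy preserves the thimble. Hence its boundary is an end.

\smallskip
\noindent\emph{Algebraic curves.} Consider a smooth algebraic curve in $\T$ whose punctures are asymptotic, with multiplicity one, to distinct translates of subtori. Near a puncture, in suitable monomial coordinates, the curve is the graph of a closed $1$--form over a half-cylinder in such a translate. This form decays exponentially, so it is exact. Cutting off a primitive, we make the curve equal to the product of a ray with a linear circle near each puncture.

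If two of the rays coincide, then the circles are disjoint, and we may bend the rays apart. Finally we truncate the rays, and place the result in $(\R^2/\Lambda\Z^2)\times T^2$ for large $\Lambda$. This gives a piece.

\smallskip
The curve $z+w=1$ gives a pair of pants. By joining pairs of pants and discs, we obtain pieces in which $L$ is a connected embedded surface of any genus with any positive number of ends.

\subsection{Singularities}

\begin{lemma}\label{singpiece}
For every reduced plane curve germ there is a piece $(U,L)$ with one marked point, at which $L$ is equisingular to the germ. The normalization of $L$ is a disjoint union of discs, one for each branch, and $U$ has a K3 summand.
\end{lemma}

\begin{proof}
We use induction on the number of cabling moves. We include in the statement that, in a chart over $\{|x|\leq\rho\}$ at the marked point, $L$ is a union of graphs of Puiseux polynomials that meet only at the origin. For the germ $y=0$, take a thimble and a Weinstein chart at an interior point.

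Consider a move on a branch $x=t^n$, $y=\phi(t)$, and let $\gamma$ be the disc containing this branch. Join the end of $\gamma$ to the end $\{|z|=e^{-1}\}$ of the cylinder $\{w=1,\ |z|\geq e^{-1}\}\subset\T$, with its complex orientation. As above, we regard a large part of $\T$ as lying in a four-torus. Its size $\Lambda$ will be chosen last.

Let $R$ be the annulus in the extended disc between the circles $\{|x|=\rho/2\}$ and $\{|z|=1\}$. It is embedded, and disjoint from the other branches. Near the inner boundary of $R$ put $\eta=y-\phi(t)$, so that $\omega=\Rea(dx\wedge d\eta)$. The $1$--form $\Rea(\eta\,dx)$ identifies a neighborhood of this part of $R$ with a neighborhood of the zero section of $T^*R$. Near the outer boundary the $1$--form $\Rea(\log w\,d\log z)$ does the same. In both cases $\omega$ is minus the differential of the tautological form, so the two identifications extend to a Weinstein neighborhood of $R$. Also extend $t$ to an orientation preserving diffeomorphism from $R$ onto a round annulus in $\C^*$, equal to a positive constant times $z$ near the outer boundary.

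Put $\lambda=n(\alpha+1)=k/m$, in lowest terms. Near the inner boundary of $R$, the branch \eqref{cable} is given by
\[
\eta\,dx=\epsilon\, b_j\,x^{\alpha}dx=\epsilon\, d(b_j't^{\lambda}),\qquad b_j'=b_j/(\alpha+1).
\]
We extend it over all of $R$ as the graph of the multivalued closed form
\begin{equation}\label{graph}
\epsilon\, d\Rea(b_j't^\lambda).
\end{equation}
For small $\epsilon$ these graphs are Lagrangians in the Weinstein neighborhood. The difference of any two sheets is locally $\epsilon\,d\Rea(ct^\lambda)$ with $c\neq0$, and this form has no zeros. Hence the graphs are embedded and pairwise disjoint.

For small $\epsilon$ there are no new intersections over $\{0<|x|\leq\rho\}$ either. Indeed, the difference between $\phi$ and any other series of the old germ has no zeros there, and it vanishes at the origin to order less than $\alpha$.

Near the outer boundary of $R$, the graph \eqref{graph} is the complex curve $\log w=\epsilon b_j''z^\lambda$, where $b_j''$ is a fixed nonzero multiple of $b_j$. Compare it with the curve $w=1+\epsilon b_j''z^\lambda$. The two $1$--forms differ by the differential of a convergent power series in $z^\lambda$ of size $O(\epsilon^2)$. We interpolate between their primitives with a fixed cutoff function. The sheets stay disjoint for small $\epsilon$, because their differences are bounded below by a constant times $\epsilon$.

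Fix such an $\epsilon$. We now continue the $j$--th branch over $\{|z|\geq1\}$ by the algebraic curve
\begin{equation}\label{outer}
(w-1)^m=c_j\,z^k,\qquad c_j=(\epsilon b_j'')^m.
\end{equation}
If $b_j=0$, we take the reduced curve $w=1$. The numbers $c_j$ are distinct, so these curves are smooth and pairwise disjoint in $\T$.

For $c_j\neq0$, the part of \eqref{outer} over $\{|z|\geq1\}$ is parametrized by $s=z^{1/m}$, and it is a planar surface. It has $k$ punctures where $w=0$, asymptotic to the cylinders $z^k=(-1)^m/c_j$. It has one more puncture where $z=\infty$, asymptotic to $w^m=c_jz^k$. All these translates of subtori are distinct. So, for large $\Lambda$, we can turn the punctures into ends as before.

For each $j$, keep the end at $z=\infty$ and join all other ends to discs. Each new branch now lies in a disc with one end. This completes the induction.
\end{proof}

\subsection{Proof of Theorem~\ref{realize}}

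Enlarge the abstract curve by adding, for each $i$, a torus $T_i$ that meets $C_i$ in one node and meets nothing else. Take the piece from Lemma~\ref{singpiece} for each germ. For each component, take a smooth piece of the same genus, with one end for each branch on that component. Join the corresponding ends. After further sums along fibers that miss the Lagrangian, we may assume that the ambient manifold $(U_0,\omega_0)$ is connected. We obtain a closed singular Lagrangian $L=\bigcup C_i\cup\bigcup T_i$ with the prescribed singularities and genera.

The manifold $U_0$ has a relatively minimal genus one Lefschetz fibration with at least $24$ singular fibers. By \cite{Matsumoto} it is diffeomorphic to a minimal elliptic surface with $\chi_h\geq2$. So it is minimal and has $K^2=0$.

The tangent planes of $L$ extend over its normalization to an oriented Lagrangian subbundle of the pullback of $TU_0$. Hence $K\cdot C_i=0$. Moreover $T_i\cdot T_j=0$ and $T_i\cdot C_j=\delta_{ij}$, so the components of $L$ are linearly independent in real homology.

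Next we find a closed $2$--form $\beta$ on $U_0$ that is positive on $L$ and equals the flat K\"ahler form near each marked point. First cut off primitives of these K\"ahler forms. Then add the pullback, under a tubular projection, of a suitable $2$--form on the smooth part of $L$. This defines $\beta$ near $L$. By linear independence, its cohomology class on a regular neighborhood of $L$ extends to $U_0$, and so $\beta$ extends.

For small $\tau>0$, the form $\omega_0+\tau\beta$ is symplectic and positive on $L$. It tames the complex structure $I$ of the chart at each marked point, because $\Rea(dx\wedge dy)(\xi,I\xi)=0$ for every vector $\xi$. Thus we have a realization with all $K\cdot C_i=0$.

Finally, for each $i$ with $k_i>0$, take the symplectic sum with the elliptic surface $E(k_i)$ along $T_i$ and a fiber. At the same time, sum $C_i$ with a section \cite[Theorem 1.4]{Gompf}. This lowers $C_i^2$ by $k_i$, without changing the genus, the singularities or the other components. By adjunction, $K\cdot C_i$ becomes $k_i$.

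The resulting manifold $U$ has $K^2=0$ and $\chi_h\geq2$, so $b^+(U)\geq3$. It is minimal by Usher's theorem \cite{Usher1}: no summand is an $S^2$--bundle, and none contains an exceptional sphere disjoint from the gluing torus. \qed

\section{Monotonicity}

In this section $Y$ is a closed symplectic $4$--manifold that is not ruled, and $D=\bigcup D_i\subset Y$ is a nonempty symplectic divisor.

\subsection{Saturated divisors}

Call $D$ \emph{saturated} if every exceptional class of $Y$ is a non-negative integer combination of the classes $[D_i]$.

\begin{lemma}\label{saturate}
Every symplectic divisor in $Y$ is contained in a saturated one.
\end{lemma}

\begin{proof}
Take $J$ generic among the structures making $D$ holomorphic. By (F4), every simple $J$--sphere not in $D$ is exceptional. By (F1) and positivity of intersections, there are finitely many of these spheres and they are pairwise disjoint. They are transverse to $D$ and miss its double points. By (F1) again, every exceptional class is a non-negative combination of these spheres and components of $D$. Isotope the spheres to meet $D$ orthogonally, and add them to $D$.
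\end{proof}

Let $D$ be saturated, and fix a compatible complex structure on a neighborhood $\nu$ of $D$. Contract smooth rational $(-1)$--curves in $D$ and in its successive images, for as long as this is possible. We obtain a holomorphic map $\pi\colon\nu\to\nu_0$. Let $C_i$ be the images of the components that are not contracted. Let $A_1,\dots,A_m$ be the total transforms in $\nu$ of the contracted curves, so that
\[
K_Y|_\nu=\pi^*K_{\nu_0}+\textstyle\sum A_k,\qquad A_k\cdot A_l=-\delta_{kl}.
\]

\begin{lemma}\label{contract}
We have $K_{\nu_0}\cdot C_i\geq0$ for all $i$, and the $A_k$ are exactly the exceptional classes of $Y$.
\end{lemma}

\begin{proof}
Suppose that $K_{\nu_0}\cdot C_i<0$. If $C_i^2<0$, then by adjunction $C_i$ is a smooth rational $(-1)$--curve, and we could have contracted it. So $C_i^2\geq0$.

Extend the complex structure to a compatible $J$ on $Y$. The effective divisor $\pi^*C_i$ meets each component of $D$ non-negatively, by the projection formula. It meets every other $J$--curve non-negatively, by positivity of intersections. By (F3) it follows that $0\leq K_Y\cdot\pi^*C_i=K_{\nu_0}\cdot C_i$, a contradiction.

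Each $A_k$ is represented by a smooth sphere of square $-1$, and $K_Y\cdot A_k=-1$. So it is exceptional by (F1). Any other exceptional class $E$ would be orthogonal to all the $A_k$. Since $E$ is a non-negative combination of the $[D_i]$, we would get $K_Y\cdot E=K_{\nu_0}\cdot\pi_*E\geq0$, which is absurd.
\end{proof}

\subsection{Locating the exceptional spheres}

The next proposition passes to a limit of holomorphic spheres over an exhaustion of $Y\setminus D$. McLean used this idea for affine varieties in \cite{McLean2}.

\begin{proposition}\label{locate}
Let $D$ be saturated, let $N$ be a compact regular neighborhood of $D$, and put $P=Y\setminus\Int N$. Suppose that $Y\setminus D$ is symplectically embedded in a closed symplectic $4$--manifold $X$. Then $X$ is not ruled, and its exceptional classes are represented by disjoint symplectic spheres in $X\setminus P$.
\end{proposition}

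\begin{proof}
Choose a compatible $J$ on $Y$ that makes $D$ holomorphic, is integrable on a small neighborhood of $D$ with closure in $\Int N$, and is generic outside that closure. Then no non-constant $J$--sphere meets $P$. Indeed, the underlying simple sphere would be regular, and hence exceptional by (F4). Its class $E$ would be a non-negative combination of the $[D_i]$, and positivity of intersections would give $E^2\geq0$.

\smallskip
\noindent\emph{Claim.} For every $a>0$ there is a compatible $J_X$ on $X$ such that no non-constant $J_X$--sphere of area at most $a$ meets $P$.

\smallskip
Exhaust $Y\setminus D$ by compact sets $P_n$, and choose compatible structures $J_n$ on $X$ that equal $J$ on $P_n$. If the claim fails, there are simple $J_n$--spheres $u_n\colon S^2\to X$ of area at most $a$ that meet $P$.

We apply the local compactness theorem for holomorphic subvarieties of bounded area \cite[Proposition 3.3]{Taubes2}, together with a diagonal argument. On compact subsets of $Y\setminus D$, a subsequence converges, both as currents and in the Hausdorff sense. The limit is a $J$--holomorphic subvariety $\Sigma\subset Y\setminus D$ with positive multiplicities. It has finite area and meets $P$.

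Since $J$ is integrable near $D$, Bishop's extension theorem \cite{Bishop} shows that the closure of $\Sigma$ is a compact $J$--curve in $Y$. Take an irreducible component that meets $P$. By our choice of $J$, its normalization has positive genus.

Hence the smooth part of $\Sigma$ contains a compact connected subsurface $S$ with two interior loops that cross exactly once. Take a tubular neighborhood $S\times D^2\subset Y\setminus D$ that meets $\Sigma$ only in $S$. For large $n$, the sphere $u_n$ misses $S\times\partial D^2$. So the projection from $u_n^{-1}(\Int S\times D^2)$ to $\Int S$ is proper. By convergence of currents, its degree is the multiplicity of $\Sigma$ along $S$, which is positive.

After a small perturbation of the two loops, their preimages are $1$--cycles in $S^2$ whose intersection number is, up to sign, this degree. This is impossible, and the claim follows.

\smallskip
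By the claim and (F5), $X$ is not ruled. Now take $a$ larger than the areas of all exceptional classes of $X$. By Gromov compactness, the conclusion of the claim persists under small perturbations of $J_X$. For a generic perturbation, the exceptional classes are represented by embedded holomorphic spheres. These are pairwise disjoint by (F1), and they miss $P$.
\end{proof}

\subsection{The substitute}

\begin{proposition}\label{substitute}
Let $D\subset Y$ be saturated, and let $\varepsilon>0$. There is a closed symplectic $4$--manifold $Z$, not ruled, with the following properties.
\begin{enumerate}
\item $Z$ contains a symplectic copy of a neighborhood of $D$.
\item The exceptional classes of $Z$ are $A_1,\dots,A_m$. In particular, $D$ is saturated in $Z$.
\item $v(Z)=0$ and $d(Z)<\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose disjoint small holomorphic discs in $\nu$, one transverse to each $D_i$ at a smooth point of $D$. Their images under $\pi$, together with the $C_i$, form a complex curve in $\nu_0$. Mark its singular points and the images of the contracted curves. Complete the $i$--th disc abstractly to a closed surface $\Gamma_i$ of large genus $h$. This defines an abstract curve.

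By Lemma~\ref{contract} and Theorem~\ref{realize}, this abstract curve has a realization in a minimal manifold $U$ with $b^+>1$ and $K_U^2=0$, such that
\[
K_U\cdot C_i=K_{\nu_0}\cdot C_i,\qquad K_U\cdot\Gamma_i=0.
\]

Because of the discs, every center of the sequence of blow-ups $\pi$ lies on the strict transform of the curve. By equisingularity we can perform the corresponding blow-ups on $U$, and we obtain $p\colon Z\to U$. At each step, add to the pulled-back symplectic form a small closed $(1,1)$--form that is supported near the new exceptional curve and positive on it. The result is a symplectic form that tames the complex structure near the exceptional curves.

The total transform of the realized curve consists of embedded symplectic surfaces with positive transverse double points, which we make orthogonal. It is the union of a divisor with the same graph and genera as $D$, which we again call $D$, and the strict transforms of the $\Gamma_i$, which we again call $\Gamma_i$. The classes $A_k$ and the numbers $K\cdot D_i$ are determined by the same data as in $Y$. So, by adjunction, the self-intersections of the $D_i$ agree as well.

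The $\Gamma_i$ are pairwise disjoint, and $\Gamma_i$ meets $D$ once, at a point of $D_i$. We have $\Gamma_i^2=2h-2-\sum_kA_k\cdot\Gamma_i$, which is non-negative for large $h$.

Since $Z\cong U\#m\CPb$, we have $v(Z)=0$ and $K_Z^2=-m$. So $Z$ has exactly $m$ exceptional classes, and by (F1) they are the $A_k$. In particular $d(Z)=p^*K_U\cdot[\omega_Z]$.

It remains to adjust the areas. For large $\Lambda$, inflate along each $\Gamma_i$ by the amount $\Lambda\,\omega_Y(D_i)-\omega_Z(D_i)>0$. The area of $D_i$ becomes $\Lambda\,\omega_Y(D_i)$. The number $d(Z)$ does not change, because $p^*K_U\cdot\Gamma_i=0$. Now divide the form by $\Lambda$. The areas of the $D_i$ then agree with those in $Y$, which gives (1) by the neighborhood theorem. The number $d(Z)$ is divided by $\Lambda$, which gives (3) for $\Lambda$ large enough.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

We may discard the ruled $Y_a$, and assume that at least one $Y_a$ remains. If some $D_a$ is empty, then $X=Y_a$ and there is nothing to prove. Put $Y=Y_1$ and $D=D_1$. Enlarging $D$ only shrinks its complement, so by Lemma~\ref{saturate} we may assume that $D$ is saturated.

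Let $Z$ be as in Proposition~\ref{substitute}, and let $N$ be a compact regular neighborhood of $D$ that is common to $Y$ and $Z$. Put $P=Y\setminus\Int N$, $P^*=Z\setminus\Int N$ and $W=X\setminus\Int P$. Thus
\[
Y=P\cup N,\qquad Z=P^*\cup N,\qquad X=P\cup W.
\]
The manifold $W$ contains $N\setminus D$ as a neighborhood of its boundary. So we can form the closed connected symplectic manifold
\[
X^*=P^*\cup W,
\]
and $Z\setminus D$ embeds symplectically in $X^*$.

Apply Proposition~\ref{locate} to both $X$ and $X^*$. Neither is ruled, and in each of them all exceptional classes are represented by disjoint symplectic spheres in $\Int W$. Disjoint exceptional spheres in $W$ represent distinct exceptional classes in either manifold. Hence $X$ and $X^*$ have the same number of exceptional classes, and a single collection of spheres represents them in both. In particular the total areas of these classes agree. By Lemma~\ref{contract} and Proposition~\ref{substitute}, the exceptional classes of $Y$ and $Z$ also agree in number and in area.

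Choose connections on the canonical bundles of the four manifolds that agree on the common parts $P$, $P^*$, $N$ and $W$. Integrating Chern--Weil forms gives
\begin{align*}
K_X^2+K_Z^2&=K_{X^*}^2+K_Y^2,\\
K_X\cdot[\omega_X]+K_Z\cdot[\omega_Z]&=K_{X^*}\cdot[\omega_{X^*}]+K_Y\cdot[\omega_Y].
\end{align*}
Combining these identities with the previous paragraph and with Proposition~\ref{substitute}(3), we obtain
\begin{equation}\label{key}
v(X)=v(Y)+v(X^*),\qquad d(X)> d(Y)+d(X^*)-\varepsilon .
\end{equation}

If $r=1$, then $v(X^*)\geq0$ and $d(X^*)\geq0$ by (F2). If $r>1$, the complements $Y_a\setminus D_a$ with $a\geq2$ lie in $W$, and hence in $X^*$. By induction on $r$, we then have $v(X^*)\geq\sum_{a\geq2}v(Y_a)$ and $d(X^*)\geq\sum_{a\geq2}d(Y_a)$. Since $\varepsilon$ is arbitrary, \eqref{key} gives the inequalities for $v$ and $d$. As $X$ is not ruled, they imply the inequality for $\kappa$. \qed

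\section{Applications}

\subsection{Surgery along negative definite divisors}

\begin{proof}[Proof of Theorem~\ref{surgery}]
Let $D$ be the divisor. In the model of Gay and Stipsicz \cite{GaySt}, the set $N\setminus D$ carries a Liouville vector field that points away from $D$ and out of $N$. Near $D_i$, its flow satisfies $\dot\varrho=\varrho+z_i$, where $\varrho$ is half the squared normal radius and $z_i>0$ is a constant. So the backward flow from $\partial N$ reaches $D$ in bounded time. It therefore embeds $N\setminus D$ in a compact piece of the symplectization of $\partial N$.

Rescale $W$, and attach it to the inner boundary of this compact piece. This gives a symplectic form on $X$ for which $Y\setminus D\subset X$. Theorem~\ref{main} gives $\kappa(X)\geq\kappa(Y)$ and $v(X)\geq v(Y)$. Both quantities are smooth invariants, so the choice of scaling does not matter.

If $Y$ is minimal and not ruled, then $D$ is saturated. By Proposition~\ref{locate}, every exceptional class of $X$ is represented by a symplectic sphere in the union of $W$ with a piece of the symplectization. Attaching such a collar does not affect minimality. So $X$ is minimal if $W$ is.
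\end{proof}

Recall from \cite{BHM} that unchaining replaces the Lefschetz fibration $V_g$ with monodromy $(t_{c_1}\cdots t_{c_{2g+1}})^{2g+2}$ by the fibration $V_g'$ with monodromy $t_{\delta_1}t_{\delta_1'}$. Here the fiber has genus $g$ and two boundary components.

\begin{corollary}\label{unchain}
If $X'$ is obtained from $X$ by unchaining, then $\kappa(X')\leq\kappa(X)$ and $v(X')\leq v(X)$.
\end{corollary}

\begin{proof}
Let $N$ be a convex neighborhood of a symplectic surface of genus $g$ and square $-2$. By Gay and Mark \cite{GayMark}, $N$ has a Lefschetz fibration with monodromy $t_{\delta_1}t_{\delta_1'}$ whose boundary open book supports the contact structure. So there is a diffeomorphism $N\cong V_g'$ that is a contactomorphism on the boundary.

Hence $X'$ is diffeomorphic to a symplectic manifold $Y$ containing $N$, and $X$ is obtained from $Y$ by replacing $N$ with the filling $V_g$. Now apply Theorem~\ref{surgery}.
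\end{proof}

The same proof applies to even chains, with a surface of square $-1$.

\subsection{Fillings of links of singularities}

\begin{proof}[Proof of Theorem~\ref{fillings}]
Write $c=2e+3\sigma$. This number is additive under gluing along closed $3$--manifolds, and it equals $K^2$ for closed symplectic manifolds.

The components $C_i$ of the exceptional curve of the minimal resolution satisfy $K\cdot C_i\geq0$. By Theorem~\ref{realize}, we can realize this curve, with these canonical degrees, in a minimal manifold $U$ with $b^+>1$ and $K_U^2=0$.

As in the proof of Proposition~\ref{substitute}, perform the $m$ blow-ups that turn it into a symplectic divisor $D$, in a manifold $Z$ with $K_Z^2=-m$. Then $D$ is saturated, and its graph is that of a good resolution of the singularity. Let $N$ be a convex neighborhood of $D$. We have $c(N)=c(\widetilde S)-m$. By Park and Stipsicz \cite{ParkSt}, $\partial N$ is the link with its canonical contact structure.

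Let $X$ be obtained from $Z$ by replacing $N$ with $W$. As in the proof of Theorem~\ref{surgery}, Proposition~\ref{locate} shows that $X$ is minimal and not ruled. By (F2),
\[
0\leq K_X^2=K_Z^2-c(N)+c(W)=c(W)-c(\widetilde S).
\]

If the singularity is rational, its link is an $L$--space \cite{Nemethi}. So $W$ is negative definite \cite{OS}. Since the link is a rational homology sphere, we have $b_3(W)=b_1(W)$, and therefore $c(W)=2-4b_1(W)-b_2(W)$. On the other hand $c(\widetilde S)=2-b_2(\widetilde S)$. The last assertion follows.
\end{proof}

\subsection{Affine surfaces}

\begin{proof}[Proof of Theorem~\ref{affine}]
The invariants $\kappa(Y)$ and $v(Y)$ are birational, so we may assume that the divisor at infinity has simple normal crossings and supports an ample divisor.

We use McLean's description of the Liouville structure on $A$ \cite[Section 5]{McLean1}. After a deformation of the K\"ahler form and an isotopy of the divisor at infinity, the latter becomes a symplectic divisor $D$, and $Y\setminus D$ has a Liouville form whose completion is $A$. Near $D$, the Liouville flow runs into $D$ in bounded time. So $Y\setminus D$ is a relatively compact open subset of $A$ that contains the skeleton.

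If every compact subset of $A$ embeds in $X$ after rescaling, then so does $Y\setminus D$. Theorem~\ref{main} gives $\kappa(X)\geq\kappa(Y)$ and $v(X)\geq v(Y)$. Conversely, the backward Liouville flow carries any compact subset of $A$ into $Y\setminus D$, rescaling the form. So $X=Y$ attains both bounds.

The class of manifolds $X$ in the statement depends only on the symplectic manifold $A$, which proves the last assertion.
\end{proof}

\end{document}
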